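\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.3cm,vmargin=3.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\RE}{Re}

\title{On the undecidability of Lagrangian displacement\\ and Lagrangian Hofer geometry}
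\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\renewcommand{\labelenumi}{(\roman{enumi})}
\maketitle

\begin{abstract}
We prove that for $n\geq 6$ no algorithm decides whether a closed connected embedded Lagrangian submanifold of $\C P^n$, of $T^{2n}$, or of the cotangent bundle of a given closed $n$-manifold is displaceable. In cotangent bundles it is also undecidable whether the Hamiltonian orbit of a Lagrangian has finite Hofer diameter. In $\R^{2n}$ the displacement energy cannot be computed up to any fixed factor. The proof combines the $s$-cobordism theorem with a way of removing the double points of an immersed Lagrangian that preserves its sheaf-theoretic rigidity.
\end{abstract}

\section{Introduction and results}

Let $(M,\omega)$ be a tame symplectic manifold of dimension $2n$ and $L\subset M$ a closed connected Lagrangian submanifold. For a compactly supported Hamiltonian $H$ with time-$1$ map $\phi_H$, put $\|H\|=\int_0^1\osc H_t\,dt$. The Hamiltonian orbit $\cL(L)$ of $L$ carries Chekanov's metric \cite{Che}
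$$\rho(L',L'')=\inf\{\|H\|\;|\;\phi_H(L')=L''\}\,.$$
The displacement energy $e(K)$ of a compact set $K$ is the infimum of $\|H\|$ over those $H$ with $\phi_H(K)\cap K=\varnothing$. The set is displaceable if $e(K)<\infty$.

Two basic questions about $L$ are whether it is displaceable and whether $\cL(L)$ is bounded. Both have been answered for many families of Lagrangians. We show that neither can be answered by a general procedure. We must first say how a Lagrangian is handed to an algorithm.

\begin{defin}
Let $N$ be a closed connected manifold with a fixed computable atlas. A \emph{code} of a closed Lagrangian $L\subset T^*N$ consists of two items. The first is a program computing, to any precision and with all derivatives, finitely many local parametrizations that cover $L$. The second is an integer $d\geq1$ such that the periods of $p\,dq$ on $L$ lie in $\frac1d\Z$. If $N$ is a Lagrangian in $M$, we fix a Weinstein neighborhood of $N$ and use the same codes for Lagrangians inside it.
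\end{defin}

\begin{rem}
The integer $d$ excludes the trivial undecidability that comes from testing real numbers for equality. Two sufficiently $C^1$-close Lagrangians with the same $d$ are Hamiltonian isotopic. So a finite part of the output of the program already determines $\cL(L)$.
\end{rem}

\noindent Our first result concerns displacement.

\begin{thm}\label{thm_displ}
Let $n\geq6$, and let $M$ be one of the following:
\begin{enumerate}
\item the cotangent bundle of a closed connected $n$-manifold $N$;
\item a closed symplectic $2n$-manifold containing a closed connected Lagrangian $N$ which is either relatively symplectically aspherical, or monotone with minimal Maslov number at least $2$ and $HF(N;\Z_2)\neq0$.
\end{enumerate}
Then no algorithm decides, from a code of a closed connected embedded Lagrangian $L\subset M$, whether $L$ is displaceable.
\end{thm}

\noindent As in \cite{Zap}, relatively symplectically aspherical means that $\omega$ and the Maslov class vanish on $\pi_2(M,N)$.

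\begin{exam}
The theorem applies to $T^*S^n$, to $\C P^n$ (take $N=\R P^n$), to the standard torus $T^{2n}$, to the monotone product of $n$ two-spheres, and to products of $n$ closed surfaces of positive genus.
\end{exam}

\noindent The second result concerns the Hofer metric. We write $L+df$ for the fiberwise translate of $L\subset T^*N$ by $df$.

\begin{thm}\label{thm_diam}
Let $N$ be a closed connected manifold of dimension $n\geq6$. No algorithm decides, from a code of a closed connected embedded Lagrangian $L\subset T^*N$, whether $(\cL(L),\rho)$ has finite diameter. This remains true for Lagrangians known in advance to satisfy one of the following:
\begin{enumerate}
\item $\cL(L)$ has finite diameter;
\item $\osc(f-f')-1\leq\rho(L+df,L+df')\leq\osc(f-f')$ for all $f,f'\in C^\infty(N)$.
\end{enumerate}
\end{thm}

\noindent In $\R^{2n}$ everything compact is displaceable, and the statement becomes quantitative. Here codes refer to action-angle coordinates near the product of $n$ circles of area $1$.

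\begin{thm}\label{thm_energy}
Let $n\geq6$ and $\lambda\geq1$. No algorithm computes, from a code of a closed connected embedded Lagrangian $L\subset\R^{2n}$, a rational number in $[e(L)/\lambda,\lambda\,e(L)]$.
\end{thm}

\begin{rem}
Let us compare this with earlier work. Zapolsky \cite{Zap} embedded normed spaces isometrically into $\cL(L)$ for certain aspherical configurations of Lagrangians. Other orbits are shown to be unbounded in \cite{Kha,Ush,Daw,Zap2}, and Polterovich and Shelukhin \cite{PS} recently treated the equator of $S^2$. The orbit of a circle in the plane is bounded \cite{Ush}. By theorem \ref{thm_diam}, no effective criterion separates the two behaviors in general.

Undecidability is known for the isomorphism problem of Liouville and contact manifolds, by Seidel \cite[corollary 6.8]{Sei} and McLean \cite{McL}, and for semifree differential graded algebras \cite{MR}. There the ambient object is the input. Here it is fixed, and may be simply connected. Nor is the undecidability one of recognizing the manifold $L$, as it is in Novikov's theorem on spheres. All our Lagrangians are explicit connected sums of members of one fixed finite list of manifolds. To our knowledge the three problems above were not previously known to be undecidable in any symplectic manifold.
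\end{rem}

\subsection{Preliminaries and notations}

Throughout, $N$ is closed and connected, of dimension $n\geq6$, with a base point $q_0$ and a computable Riemannian metric. We put $D_r=\{|p|<r\}\subset T^*N$. When $N\subset M$, we scale the metric so that the Weinstein neighborhood contains $\overline{D}_2$. Signs are chosen so that the flow of a function $f(q)$ is translation by $df$.

Let $k=\F_4$, the field with four elements. A \emph{sheaf} is an object of the unbounded derived category of sheaves of $k$-vector spaces on $N\times\R$, or on an open subset of it. Its microsupport is denoted by $SS$. We refer to \cite{KS}, and to \cite{RS,GV} for unbounded complexes. A sheaf $\cG$ \emph{lies over} a compact set $K\subset T^*N$ if every nonzero covector in $SS(\cG)$ has the form
$$(q,t;-\tau p,\tau)\,,\qquad \tau>0\,,\quad(q,p)\in K\,.$$
Translation by $c$ in the variable $t$ is denoted by $T_c$. For a continuous function $f$ on $N$ let $E_f=k_{\{t\geq f(q)\}}$. If $f$ is smooth, $E_f$ lies over the graph of $df$. If $f\leq g$, then $\Hom(E_f,E_g)=k$ is spanned by the restriction map.

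\begin{defin}
A compact set $K\subset T^*N$ \emph{carries the zero section with error $\eps$} if there are a sheaf $\cG$ lying over $K$ and morphisms $E_{-\eps}\to\cG\to E_\eps$ whose composition is nonzero.
\end{defin}

We use the standard facts of computable analysis freely. Flows, implicit functions and Morse charts of computable data are computable. Transversality and strict inequalities on compact sets can be confirmed in finite time when they hold. Hence an object satisfying finitely many such open conditions can be found by search whenever it exists.

\subsection{Proofs of main results}

The main results follow from one construction, one rigidity statement and one elementary lemma. The construction is carried out in section \ref{sec_constr}.

\begin{thm}\label{thm_constr}
There are a recursively enumerable, non-recursive set $I\subset\mathbb N$, a closed $n$-manifold $Y$, and an algorithm with the following property. Given $i\in\mathbb N$ and a rational $\eps>0$, it outputs a code of a closed connected embedded Lagrangian $L_{i,\eps}\subset D_\eps$ such that:
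\begin{enumerate}
\item if $i\in I$, a Hamiltonian isotopy supported in $D_\eps$ moves $L_{i,\eps}$ off the fiber $T^*_{q_0}N$;
\item if $i\notin I$, then $L_{i,\eps}$ carries the zero section with error $\eps$;
\item $L_{i,\eps}$ is diffeomorphic to a connected sum of $Y$ with copies of $N$ and of $S^{n-1}$-bundles over $S^1$.
\end{enumerate}
\end{thm}

\noindent The rigidity statement is proved in section \ref{sec_rigid}.

\begin{prop}\label{prop_rigid}
Let $K\subset D_\eps$ carry the zero section with error $\eps$.
\begin{enumerate}
\item If $H$ is a Hamiltonian on $T^*N$ with $\phi_H(K)=K+df$, then
$$\|H\|\geq\osc f-\eps(2+\diam N)\,.$$
\item If $N\subset M$ is as in theorem \ref{thm_displ} and $\eps$ is below a constant depending only on $(M,N)$, then $K$ is not displaceable in $M$.
\item If $N\subset\R^{2n}$ is the product of circles of area $1$ and $\eps$ is below a constant depending only on $n$, then $e(K)\geq1/20$.
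\end{enumerate}
\end{prop}

\begin{lemma}\label{lemma_flex}
There are constants $\eps_1,C>0$ with the following property. If $\eps\leq\eps_1$ and a compact set $K\subset D_\eps$ misses $T_{q_0}^*N$, then $K$ can be displaced in $D_1$ with energy at most $C\eps$. If $K$ is a Lagrangian, its orbit in $T^*N$ has finite diameter.
\end{lemma}

\begin{proof}
Take a chart of radius $4$ centered at $q_0$, with radial coordinate $r$. Choose $\chi\geq0$ with $\chi(0)=1$, $\chi(r)=0$ for $r\geq3$, and $\chi'\geq-1/2$. The radial maps $r\mapsto r+s\chi(r)$, $s\in[0,1]$, form an isotopy of embeddings of $N\setminus\{q_0\}$ into itself, and their inverses have uniformly bounded differentials. Cut off the cotangent lift of this isotopy near the trace of $K$. It moves $K$ into $D_{C_1\eps}$ and off the fibers over the unit ball of the chart, with $C_1$ independent of $K$.

Fix a function $f$ with no critical points outside that ball. Translation by $C_2\eps\,df$, for a fixed large $C_2$, displaces the new set, and it does so within $D_1$ if $\eps$ is small. The first claim follows, since displacement energy is invariant under Hamiltonian diffeomorphisms.

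For the second claim we may assume that $df\neq0$ over the projection of $K$. Put $K_s=K+s\,df$. There is $s_0$ such that $K_s\cap K=\varnothing$ for $s\geq s_0$, and $K_s$ leaves every compact set as $s\to\infty$. Cutting off the isotopy $K_s$ away from $K$ shows that $\rho(K,K_s)=\rho(K,K_{s_0})$ for $s\geq s_0$. Given a compactly supported Hamiltonian diffeomorphism $\phi$, choose $s\geq s_0$ with $K_s$ outside its support. Then
$$\rho(K,\phi K)\leq\rho(K,K_s)+\rho(\phi K_s,\phi K)=2\rho(K,K_{s_0})\,.\qedhere$$
\end{proof}

\begin{proof}[Proof of theorems \ref{thm_displ}, \ref{thm_diam} and \ref{thm_energy}]
Fix a small rational $\eps$, independent of $i$, and put $L_i=L_{i,\eps}$.

Let $i\in I$. By theorem \ref{thm_constr} and lemma \ref{lemma_flex}, $L_i$ is displaceable in $D_1$ with energy at most $C\eps$, and its orbit in $T^*N$ is bounded.

Let $i\notin I$. By proposition \ref{prop_rigid}, $L_i$ is not displaceable in the manifolds of theorem \ref{thm_displ}, and $e(L_i)\geq1/20$ in $\R^{2n}$. In $T^*N$ we have $\rho(L_i+df,L_i+df')=\rho(L_i+d(f-f'),L_i)$. This is at most $\osc(f-f')$. By proposition \ref{prop_rigid} it is at least $\osc(f-f')-1$, provided $\eps(2+\diam N)\leq1$.

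An algorithm as in any of the three theorems would therefore decide membership in $I$. For theorem \ref{thm_energy} we take $\lambda^2C\eps<1/20$.
\end{proof}

\subsection{Discussion}

The complement of $I$ is not recursively enumerable, so the proof gives slightly more.

\begin{coroll}
Let $M$ be as in theorem \ref{thm_displ}. Any procedure that enumerates codes of non-displaceable Lagrangians in $M$ omits infinitely many of the non-displaceable $L_i$. In particular, for any sound recursively axiomatized theory, there are non-displaceable Lagrangians in $M$ whose non-displaceability that theory does not prove. \qed
\end{coroll}

Several ingredients have predecessors. The link between the $s$-cobordism theorem and Lagrangian intersections goes back at least to Eliashberg and Gromov \cite{EG}, and local systems of infinite rank were used by Damian \cite{Dam}. Sheaf-theoretic non-displaceability is due to Tamarkin \cite{Tam}. Sums of all translates of a sheaf are the usual way to treat non-exact Lagrangians \cite{AI2,IK}. Proposition \ref{prop_rigid}(i) is modeled on the lower bound in \cite{Zap}, with two cotangent fibers as the auxiliary Lagrangians.

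The main technical step is the passage from immersed to embedded Lagrangians. Polterovich's surgery \cite{Pol} removes a double point, but it deforms the Floer theory \cite{PW} and may obstruct it. We replace each double point by seven necks, arranged so that their total effect is a change of gauge. One of our two local models is the Stokes filtration familiar from spectral networks \cite{GMN}.

The bound $n\geq6$ comes from the $s$-cobordism theorem. We do not know what happens in lower dimensions, or for Lagrangians of a fixed simple type such as tori. Nor do we obtain theorem \ref{thm_diam} in closed manifolds.

\section{Rigidity of sets carrying the zero section}\label{sec_rigid}

\subsection{Background on sheaves}

We use the following known facts.

\medskip\noindent(S1) The microsupport of an extension, a direct sum or an increasing union is contained in the closure of the union of the microsupports of its constituents \cite[\S3]{GV}. For Lipschitz $f$, the sheaf $E_f$ lies over the graph of the Clarke differential of $f$ \cite[proposition 5.3.8]{KS}.

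\medskip\noindent(S2) A Hamiltonian $H$ on $T^*N$ defines an autoequivalence $\Phi_H$ of the category of sheaves, commuting with translations. It transforms the nonzero part of the microsupport by the homogeneous lift of $\phi_H$ \cite{GKS}. It preserves vanishing for $t\ll0$, and $\Phi_HE_c$ is constant of rank one for $t\gg0$.

\medskip\noindent(S3) Put $a=\int_0^1\min H_t\,dt$ and $b=\int_0^1\max H_t\,dt$. On sheaves lying over compact sets there are natural transformations $T_a\to\Phi_H\to T_b$. They are the continuation maps of the family given by the isotopy, after a shear in $t$; see \cite{GKS,AI1} and \cite[\S3]{Kuo}. A continuation map is invertible wherever the family is locally constant in the parameter. In particular, on $E_c$ both maps are invertible for $t\gg0$. Also, if $H$ is autonomous, $H=b$ near $K$, and $\cG$ lies over $K$, then $\Phi_H\cG\to T_b\cG$ is an isomorphism.

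\medskip\noindent(S4) The persistence module $c\mapsto\Hom^*(E_0,T_c\Phi_HE_0)$ is the filtered Floer cohomology of the pair $(N,\phi_H(N))$ in $T^*N$; see \cite{Vit} and \cite[\S5]{GV}. So its finite bars have the same lengths as those of the Floer complex of $H$ relative to $N$. Its infinite bars start at the negatives of the starting points of the infinite bars of that complex. Passing from $\Z_2$ to $k$ does not change barcodes.

\subsection{The lower bound for the Hofer distance}

\begin{proof}[Proof of proposition \ref{prop_rigid}(i)]
Let $E_{-\eps}\to\cG\to E_\eps$ be as in the definition. Apply $\Phi_H$, compose with the maps of (S3), and shear by $(q,t)\mapsto(q,t-f(q))$. We get a sheaf $\cG'$ lying over $K$ and morphisms
$$E_{g-c}\to\cG'\to E_{g+c}\,,\qquad g=-f+\tfrac{a+b}2\,,\quad c=\eps+\tfrac12\|H\|\,,$$
with nonzero composition. The first morphism determines a global cohomology class $\varsigma$ of $\cG'$. This class vanishes on $\{t<g-c\}$, and its image in $E_{g+c}$ is nonzero at every point of $\{t\geq g+c\}$.

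Pull everything back to $\R^2$ along a unit speed geodesic with parameter $s$, passing through $q$ at $s=0$ and through $q'$ at $s=d(q,q')$. The pullback is non-characteristic, so its microsupport satisfies $|\sigma|\leq\eps\tau$, where $\sigma$ is dual to $s$. Let $\gamma=\{t\leq-\eps|s|\}$. By \cite[propositions 5.2.3 and 3.5.3]{KS}, restriction from $U+\gamma$ to $U$ is an isomorphism on cohomology for every convex open set $U$.

Take for $U$ a small disk around a point $(0,t)$ with $t<g(q)-c$. Then $\varsigma$ vanishes on $U+\gamma$, so this set misses $\{t\geq g+c\}$. It follows that $g(q)-g(q')\leq2c+\eps\,d(q,q')$ for all $q,q'$, which is the claim.
\end{proof}

\subsection{From the cotangent bundle to the ambient manifold}

Let $N\subset M$ be as in parts (ii) or (iii) of the proposition. Let $\sA>0$ generate $\omega(\pi_2(M,N))$. If this group is trivial, read $\sA\Z=\{0\}$ and ignore conditions involving the size of $\sA$.

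Let $B(H)$ be the barcode of the Floer complex of $H$ relative to $N$ in $M$, generated by capped chords, with $\Z_2$ coefficients. For degenerate $H$ it is defined as a limit. It is $1$-Lipschitz with respect to $\int_0^1\max|H_t|\,dt$. It depends only on the homotopy class of the path $\phi_H^t$ relative to its endpoints, where $H$ is assumed to have zero mean if $M$ is closed. See \cite{LZ,UZ,KSh}.

\begin{lemma}\label{lemma_bars}
There is $\hbar>0$ with the following property. Let $K\subset D_1$ carry the zero section with error $\eps<\hbar/2$. Let $H$ be autonomous and supported in $D_1$, with $0\leq H\leq b$ and $H=b$ near $K$. Then every bar of $B(H)$ longer than $2\eps$ starts in $[b-2\eps,b]+\sA\Z$.
\end{lemma}

\begin{proof}
We first work in $T^*N$. By (S3) we have a morphism
$$E_{b-\eps}\to T_b\cG\xleftarrow{\ \sim\ }\Phi_H\cG\to\Phi_HE_\eps\,.$$
By naturality its composition with $\Phi_HE_\eps\to E_{b+\eps}$ is nonzero. After a translation we thus have morphisms $E_{b-2\eps}\to\Phi_HE_0\to E_b$, both invertible for $t\gg0$. Composing them in the other order gives a nonzero element of
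$$\Hom(\Phi_HE_0,T_{2\eps}\Phi_HE_0)=\Hom(E_0,E_{2\eps})=k\,,$$
that is, a nonzero multiple of the translation morphism. So the module in (S4) is interleaved with that of $E_b$. Hence the Floer complex of $H$ in $T^*N$ has finite bars of length at most $2\eps$, and its infinite bars start in $[b-2\eps,b]$.

Now replace $H$ by a small nondegenerate perturbation supported in $D_1$. These bounds change arbitrarily little, and we suppress the change. On the shell $\overline{D}_2\setminus D_1$ use a fixed almost complex structure of contact type. All chords lie in $D_1$, so the complex in $M$ is spanned by the generators of the complex in $T^*N$ and their recappings. Its differential is $\partial=\partial_0+\partial'$, where $\partial_0$ counts the strips contained in $D_2$. By the maximum principle $\partial_0$ is the differential in $T^*N$. The remaining strips cross the shell, where they are holomorphic. By the monotonicity lemma, $\partial'$ therefore lowers the action by at least some $\hbar>0$ independent of $H$.

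Choose a barcode basis for $\partial_0$. It consists of generators $z_l$ of infinite bars, and of pairs with $\partial_0y_l=x_l$ whose actions differ by at most $2\eps$. Let $z$ be a $\partial$-cycle whose action $\alpha$ is not in $[b-2\eps,b]+\sA\Z$. No $z_l$ has action $\alpha$. No $y_l$ of action $\alpha$ occurs in $z$ either, because $\partial_0z=\partial'z$ has action at most $\alpha-\hbar$. So the top part of $z$ is a sum of elements $x_l$. Let $y$ be the sum of the corresponding $y_l$. Then $y$ has action at most $\alpha+2\eps$, and $z+\partial y$ has action less than $\alpha$. Thus no bar longer than $2\eps$ starts at $\alpha$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop_rigid}(ii) and (iii)]
Suppose that $\psi=\phi_{H'}$ displaces $K$. Choose $G\colon M\to[0,1]$ equal to $1$ near $K$, with support in $D_1$ and displaced by $\psi$. Put $G'=G-G\circ\psi^{-1}$. The Hamiltonian $sG'$ generates the path $\theta\mapsto[\phi_G^{s\theta},\psi]$. This path is homotopic, relative to its endpoints, to $\theta\mapsto[\phi_G^s,\phi_{H'}^\theta]$. The Hamiltonian of the latter is a difference of two symplectic pullbacks of $H'_\theta$. Moreover $|sG'-2sG|\leq s$. So for $s\geq0$ the bottleneck distances satisfy
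\begin{equation}\label{eq_comm}
d\big(B(sG'),B(0)\big)\leq\|H'\|\,,\qquad d\big(B(sG'),B(2sG)\big)\leq s\,.
\end{equation}

In case (ii), let $2\eps<\min(\hbar,\sA)$ and let $\ell$ be the spectral invariant of a nonzero Floer class \cite{Lec,LZ}. It is the starting point of an infinite bar, and it has the same Lipschitz and invariance properties as $B$. By lemma \ref{lemma_bars}, the continuous function $s\mapsto\ell(2sG)-2s$ takes values in $[-2\eps,0]+\sA\Z$, so it is bounded. But the estimates behind \eqref{eq_comm} give $\ell(2sG)\leq\ell(0)+\|H'\|+s$. For large $s$ this is a contradiction.

In case (iii) we have $\sA=1$. The barcode $B(0)$ is that of the pearl complex of $N$, so it is nonempty and has integer endpoints. After recapping, it contains a bar of length at least $1$ starting at $0$. Take $s=1/10$ and $2\eps<\min(\hbar,1/20)$, and suppose $\|H'\|<1/20$. By \eqref{eq_comm}, $B(2sG)$ has a bar of length at least $7/10$ that starts in $(-3/20,3/20)$. By lemma \ref{lemma_bars} it must start in $[3/20,1/5]+\Z$, a contradiction.
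\end{proof}

\section{Construction of the Lagrangians}\label{sec_constr}

\subsection{A family of cobordisms}

Let $\Gamma_0$ be a finitely presented group with unsolvable word problem \cite{Boo}, and put $\Gamma=\Gamma_0*\Z$. Let $w_i$ be the commutator of the $i$-th word in the generators of $\Gamma_0$ with the generator of $\Z$. The set $I=\{i\,|\,w_i=1\text{ in }\Gamma\}$ is recursively enumerable and not recursive. For $i\notin I$ the element $w_i$ has infinite order.

Embed a presentation complex $Q$ of $\Gamma$ in $\R^n$, and let $R$ be a smooth regular neighborhood of it. The domain $R$ does not depend on $i$. Since $Q$ has codimension at least $4$, the pair $(R,\partial R)$ is $3$-connected.

Put $w=w_i$. Let $Q_w$ be obtained from $Q\vee S^1$ by attaching a $2$-cell along
$$x\cdot wx^{-1}w^{-1}\cdot w^2xw^{-2}\,,$$
where $x$ denotes the new circle. This word becomes trivial when $x=1$. So the inclusion of $Q$ extends to a map $Q_w\to R$ that kills $x$. By general position we can deform this map to an embedding into $\partial R$. Choose $g\colon\partial R\to\R$, with regular value $0$, such that $R_-=\{g\leq0\}$ is a regular neighborhood of $Q_w$. Put $R_+=\{g\geq0\}$. Since $Q_w$ has codimension at least $3$ in $\partial R$, the map $\pi_1R_+\to\pi_1R$ is an isomorphism.

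\begin{lemma}\label{lemma_alt}
If $i\in I$, then $R_-\to R$ is a simple homotopy equivalence. If $i\notin I$, then $H^*(R,R_-;V)\neq0$, where $V$ is the local system with fiber $k[\Gamma]$.
\end{lemma}

\begin{proof}
If $w=1$, the attaching map is homotopic to $x$. Then $Q\to Q_w$ is a simple homotopy equivalence, and so is $Q\to R$, which gives the first claim.

In general $H^{*+1}(R,R_-;V)=H^*(Q_w,Q;V)$. The latter is the cohomology of a two-term complex $V\to V$. Its differential is the Fox derivative of the attaching word with respect to $x$ at $x=1$, namely $1-w+w^2$. If $w$ has infinite order, $V$ is a free $k[w^{\pm1}]$-module, and this map is not onto.
\end{proof}

Attach to $R$ a thin outer normal collar in $\R^n$, with coordinates $(y,s)\in\partial R\times[0,s_0]$. Define
$$h=0\ \text{ on }R\,,\qquad h=e^{-1/s}g(y)\ \text{ on the collar}\,.$$
The functions $g$ and $dg$ do not vanish simultaneously. So $h$ has no critical points outside $R$, and if $s_0$ is small, $|\nabla h|$ has positive $s$-derivative for $s>0$.

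For $0<s_1\leq s_0$ and sufficiently small $c>0$, put $F(s_1,c)=R\cup\{s\leq s_1,\ |h|\leq c\}$. This is a compact manifold with corners. It is a cobordism between the faces $\partial_\pm=\{h=\pm c\}$, and $h$ is a submersion on the remaining face. Retracting along the collar identifies the pairs $(F(s_1,c),\partial_\pm)$ with $(R,R_\pm)$ up to simple homotopy.

\begin{lemma}\label{lemma_hprime}
If $i\in I$, there are functions $h'$ without critical points which are arbitrarily $C^1$-close to $h$ and equal to $h$ outside an arbitrarily small neighborhood of $R$.
\end{lemma}

\begin{proof}
The inclusion of $\partial_-$ into $F(s_1,c)$ is a simple homotopy equivalence. The inclusion of $\partial_+$ is an isomorphism on $\pi_1$, hence a homotopy equivalence by duality. Since $n\geq6$, the relative $s$-cobordism theorem \cite{Ker} gives a function $h_1$ on $F(s_1,c)$ without critical points, equal to $h$ near the boundary.

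Let $\lambda(s)$ be nondecreasing, equal to a constant $\lambda_0>0$ for $s\leq s_1$ and to $1$ for $s\geq2s_1$, with $\lambda'\leq2/s_1$. Put $h'=\lambda_0h_1$ on $F(s_1,c)$ and $h'=\lambda(s)h$ elsewhere. The second expression has no critical points, for the same reason as $h$. Choosing first $s_1$ and then $\lambda_0$ small makes $h'-h$ small in $C^1$.
\end{proof}

\subsection{The immersed Lagrangian}

Fix $F=F(s_0,c)$, and a cutoff function $\chi$ equal to $1$ near $R$ and supported in the interior of $F$. Let $\eta>0$ be small. Let $P$ be the orthogonal projection from the $n$-sphere of radius $\eta$ onto the closed ball of radius $\eta$ in $\R^n$.

Inside that ball choose a small ball $B$, away from the origin, consisting of regular values of $-\nabla h$. Choose a small open disk $\Delta\subset P^{-1}(B)$. Identify $S^n\setminus\Delta$ with a ball in $N$ in such a way that $q_0$ is a pole. Extend $P$ to a smooth map $\iota\colon N\to\R^n$ sending the rest of $N$ into $B$. Consider the generating function
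$$S\colon N\times F\to[-c,c]\,,\qquad S(q,\xi)=h(\xi)+\chi(\xi)\langle\iota(q),\xi\rangle\,.$$
For small $\eta$ its fiberwise critical points lie where $\chi=1$. They form the set
$$\Sigma=\{(q,\xi)\;|\;\iota(q)=-\nabla h(\xi)\}\,.$$

This set is cut out transversely. Indeed, $\iota$ is a submersion on the open hemispheres, $B$ consists of regular values of $-\nabla h$, and $\eta$ is a regular value of $|\nabla h|$. With $P$ in place of $\iota$, we would get the double $Y$ of $\{|\nabla h|\leq\eta\}\cong R$. Passing to $\iota$ replaces finitely many disks by punctured copies of $N$. So $\Sigma$ is a connected sum of $Y$ with copies of $N$, and in particular it is connected.

The map $(q,\xi)\mapsto(q,\partial_qS)$ is an exact Lagrangian immersion $j\colon\Sigma\to T^*N$ with primitive $S$. On a small ball $O$ around $q_0$ use $\iota$ as a coordinate. Over $O$ the immersion is an embedding, with image
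\begin{equation}\label{eq_graph}
\{(q,p)\;|\;q\in O\,,\ p\in F\,,\ q=-\nabla h(p)\}\,.
\end{equation}

We say that an exact Lagrangian immersion with a chosen primitive is in \emph{standard position} if the following hold. Its only self-intersections are finitely many double points, lying over distinct points of $N$. If a double point lies over $x$, the immersion is transverse to $T_x^*N$, and the primitive takes distinct values at the preimages of this fiber. Finally, the primitives of the two sheets through the double point, taken in a suitable order, have a difference with a nondegenerate maximum at $x$.

We can achieve standard position without changing \eqref{eq_graph}. First perturb $S$ slightly, away from $O$ and from $\partial F$. This makes the self-intersections transverse double points, at each of which the two values of the primitive differ. The symplectic group is transitive on transverse pairs of Lagrangian planes. So a Hamiltonian isotopy supported near the double points gives the condition on maxima. A further small Hamiltonian perturbation gives the remaining conditions. We keep the notation $j$ for the resulting immersion.

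\begin{lemma}\label{lemma_F}
There is a computable $c_0$, bounding the absolute value of the primitive of $j$, with the following property. If $i\notin I$, there is a sheaf $\cF$ such that:
\begin{enumerate}
\item $\cF$ vanishes for $t\ll0$;
\item the nonzero part of $SS(\cF)$ is exactly the cone over the Legendrian lift of $j$;
\item there are morphisms $E_{-c_0}\to\cF\to E_{c_0}$ with nonzero composition.
\end{enumerate}
\end{lemma}

\begin{proof}
By (S2) and (S3) it suffices to treat the immersion generated by the perturbed function $S$. Let
$$Z=\{(q,\xi,t)\;|\;t\geq S(q,\xi)\,,\ \xi\notin\partial_-\}\,,$$
and let $\cF$ be the direct image of $V\otimes k_Z$ on $N\times\R$. Its stalk at $(q,t)$ is $H^*(\{S(q,\cdot)\leq t\},\partial_-;V)$. Near $\partial F$ we have $S=h$, and $h$ is a submersion on the side face. So the boundary contributes nothing, and the usual estimate for generating functions shows that the nonzero part of $SS(\cF)$ is contained in the cone in (ii).

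Let $\mathsf H=H^*(F,\partial_-;V)$, which is nonzero by lemma \ref{lemma_alt}. The inclusions $\{t\geq-c\}\supset\{t\geq S\}\supset\{t\geq c\}$ give morphisms $\mathsf H\otimes E_{-c}\to\cF\to\mathsf H\otimes E_c$ whose composition is the restriction map. Choosing a nonzero class in $\mathsf H$ and shifting degrees gives (iii). In particular $\cF$ is not locally constant. The cone is a connected Lagrangian manifold, so the involutivity theorem \cite[theorem 6.5.4]{KS} gives equality in (ii).
\end{proof}

\subsection{Removing the double points}

We now modify $j$ near each double point, in a way that does not depend on whether $i\in I$. Let the double point lie over $x$. Over a small ball $X$ around $x$, the sheets of $j$ are the graphs of $df_l$, where the functions $f_1<f_2<\dots$ are given by the primitive. Two sheets, with indices $a$ and $b$, pass through the double point. In a Morse chart, $f_b-f_a=\ell_0-|q|^2$.

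\begin{lemma}\label{lemma_f}
There are a Lipschitz function $f$ on $X$, rational numbers $\ell'<\ell$, a number $\beta>0$, and points $x_0,x_1,x_2,x_3$ on the first coordinate axis, separated by hyperplanes $P_1,P_2,P_3$ orthogonal to the axis, such that:
\begin{enumerate}
\item near $x_j$ we have $f=\ell-2\beta|q-x_j|$;
\item in coordinates $(y,z)\in\R\times\R^{n-1}$ centered where $P_j$ meets the axis, near the \emph{slit} $Z_j=\{y=0,\ |z|\leq\beta\}$ we have
$$f=\ell'-\RE\int_\beta^{|z|+\sqrt{-1}\,y}2\sqrt{\zeta^2-\beta^2}\,d\zeta\,,$$
where the root is asymptotic to $\zeta$ at infinity; moreover $f<\ell'$ on $P_j\setminus Z_j$;
\item away from the points $x_j$ and the slits, $f$ is smooth and $df\neq0$;
\item outside a ball around $x$ we have $f=f_b-f_a<\ell'$.
\end{enumerate}
The ball in (iv), the Lipschitz norm of $f-(f_b-f_a)$, and $|\ell-\ell_0|+|\ell'-\ell_0|$ can all be made arbitrarily small.
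\end{lemma}

\begin{proof}
Write $q=(q_1,q')$. Let $\psi(q_1)$ equal $-q_1^2$ outside a compact set and have exactly seven critical points: four maxima of one height and three minima of another. Near each of them take $\psi$ to be a constant plus or minus the squared distance. Put
$$f_0=-|q|^2+\lambda(|q'|)\big(\psi(q_1)+q_1^2\big)\,,$$
where $\lambda$ is a cutoff equal to $1$ near $0$ and varying so slowly that $f_0$ has negative derivative in $|q'|$ off the axis. Then $f_0$ has four maxima and three saddles of the form $y^2-|z|^2$, and no other critical points. Rescale it to $\ell_0+\delta^2f_0(q/\delta)$ with $\delta$ small. Adjust the two heights of $\psi$ so that the critical values $\ell,\ell'$ are rational.

Near a maximum, replace $r^2=|q-x_j|^2$ by a function of $r$ with positive derivative that equals $2\beta r$ near $0$.

The integral in (ii) has a single-valued real part, because the period around $[-\beta,\beta]$ is imaginary. The real part is even in $|z|$. So the function in (ii) is smooth, without critical points, off the slit. It is less than $\ell'$ on $\{y=0,\ |z|>\beta\}$. As $\beta\to0$ it converges to $\ell'+y^2-|z|^2$ in $C^\infty$ on compact sets away from the origin. For small $\beta$ we can therefore interpolate between the two on a fixed annulus without creating critical points.
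\end{proof}

Put $m=(f_a+f_b)/2$, $\tilde f_a=m-f/2$, $\tilde f_b=m+f/2$, and $\tilde f_l=f_l$ for the other sheets. Replace the graphs of $df_a$ and $df_b$ by the closure of the union of the graphs of $d\tilde f_a$ and $d\tilde f_b$. Doing this at every double point gives a set $L\subset T^*N$.

We check that $L$ is a smooth embedded Lagrangian. After subtracting $dm$, the new part is the closure of the graphs of $\pm df/2$. These graphs are disjoint by (iii), and they miss the other sheets when the modification is small. There are two kinds of special points.
\begin{itemize}
\item Near $x_j$ the closure is the cylinder $\{(x_j+s\mathbf e,\beta\mathbf e)\,|\,s\in\R,\ \mathbf e\in S^{n-1}\}$.
\item Near $Z_j$ and away from $z=0$, it is obtained by rotating the smooth complex curve $\varpi^2=\zeta^2-\beta^2$ about the $y$-axis. Near an interior point of $Z_j$ we have $f\geq\ell'$, and $\sgn(y)(f-\ell')$ is smooth with nonzero differential. There the closure consists of the two disjoint graphs of $\pm\frac12d\big(\sgn(y)(f-\ell')\big)$.
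\end{itemize}
Each $x_j$ and each $Z_j$ thus contributes a neck $S^{n-1}\times\R$. Hence $L$ is a connected sum of $\Sigma$ with $S^{n-1}$-bundles over $S^1$, seven for each double point. Across a neck the primitive jumps by $\pm\ell$ or $\pm\ell'$. So the periods of $L$ are integer combinations of these rational numbers.

We make the smallness precise. Let $\kappa>0$ be the least gap between the numbers $f_l(x)$, and put $\mu=\min(\kappa,1)/20$. We choose $X$ and $f$ so that on $X$
\begin{equation}\label{eq_small}
|f_l-f_l(x)|\,,\quad|\tilde f_l-f_l(x)|\,,\quad|\ell-\ell_0|\,,\quad|\ell'-\ell_0|\ \leq\ \mu\,.
\end{equation}
We also take the balls $X$ of the various double points disjoint from each other and from $O$.

\subsection{A sheaf over the embedded Lagrangian}

\begin{prop}\label{prop_sheaf}
If $i\notin I$, then $L$ carries the zero section with error $c_0+1$.
\end{prop}

\begin{proof}
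Let $\cF$ be given by lemma \ref{lemma_F}. We modify a sum of translates of $\cF$ over each ball $X$. The field $k$ has characteristic $2$, so there are no signs.

\medskip\noindent\emph{Step 1: a local model for $\cF$.}
Straightening the disjoint graphs of the $f_l$ shows that over $X$ the sheaf $\cF$ is pulled back from a sheaf on $\R$ that jumps at finitely many points. Such a sheaf decomposes into bars. So over $X$
$$\cF\cong\Big(\bigoplus\nolimits_lC_l\otimes E_{f_l},\ \partial\Big)\,,$$
where the $C_l$ are graded vector spaces and $\partial C_l\subset\bigoplus_{l'>l}C_{l'}$. By lemma \ref{lemma_F}(ii), every $C_l$ is nonzero.

Let $W$ be an infinite-dimensional vector space, at least as large as all the $C_l$ at all double points. Put
$$\hat\cF=\bigoplus_{c\in\R,\ d\in\Z}T_c\cF[d]\otimes W\,.$$
This sheaf contains $\cF$ as a summand and lies over $j(\Sigma)$. Over $X$ it equals $(\bigoplus_{l,c}C_{l,c}\otimes E_{f_l+c},\partial)$, where every $C_{l,c}$ has dimension $\dim W$ in every degree. Put $\hat C=\bigoplus C_{l,c}$.

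For $e=\sum e_{l,c}\in\hat C$ define the \emph{height}
$$\nu_q^{\rm old}(e)=\min\{f_l(q)+c\;|\;e_{l,c}\neq0\}\,,$$
and define $\nu_q^{\rm new}$ in the same way using $\tilde f_l$. Given any such family $\nu$ with $q\mapsto\nu_q(e)$ continuous, the subspaces $\{e\,|\,\nu_q(e)>t\}$ are the stalks of a subsheaf of the constant sheaf $\hat C$ on $X\times\R$. Denote the quotient by $\cV(\nu)$. Then $\hat\cF=(\cV(\nu^{\rm old}),\partial)$ over $X$.

\medskip\noindent\emph{Step 2: new heights.}
Choose isomorphisms, for all $c$,
$$u\colon C_{b,c}\to C_{a,c+\ell'}\ \text{ of degree }0\,,\qquad v\colon C_{a,c}\to C_{b,c-\ell}\ \text{ of degree }1-n\,,$$
and extend them by zero to $\hat C$. Then $u^2=v^2=0$. The operator $u$ does not lower $\nu^{\rm new}_q$ where $f(q)\leq\ell'$. The operator $v$ does not lower $\nu_q^{\rm new}$ at the points $x_j$.

Let $\lambda_0,\dots,\lambda_3$ be the four elements of $k$. Put $\theta_j=1+\lambda_ju$, so that $\theta_j^2=1$, and put $v_j=\theta_jv\theta_j$. We have $\sum_j\lambda_j^r=0$ for $r=0,1,2$, and therefore
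\begin{equation}\label{eq_sum}
v_0+v_1+v_2+v_3=0\,.
\end{equation}
The hyperplanes $P_j$ cut $X$ into four slabs. On the closed slab containing $x_j$ put
$$\nu_q=\nu_q^{\rm new}\circ\theta_j\,.$$
Where $f\leq\ell'$, each $\theta_j$ preserves $\nu_q^{\rm new}$. So the definitions agree on the hyperplanes, $\nu$ is continuous, and $\nu=\nu^{\rm old}$ outside a compact subset of $X$. Note that $v_j$ does not lower $\nu_{x_j}$.

\medskip\noindent\emph{Step 3: a new differential.}
Decompose $\R^n\supset X$ into cells as follows. For $2\leq r\leq n$ the $r$-cells are the two halves $\{\pm q_r>0\}$ of the coordinate subspace $\R^r$. The $1$-cells are the five intervals into which the points $x_j$ cut the axis, and the $0$-cells are these four points. Let $\cR^r$ be the sum of the constant sheaves on the closures of the cells of codimension $r$. Let the differential $d$ be the sum of the restriction maps to faces. Inspection of stalks shows that $\cR$ is a resolution of $k_X$. The inclusion of the summand $k_{x_j}\subset\cR^n$ represents the Gysin map $k_{x_j}\to k_X[n]$.

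Restriction from the half-space $\{q_n\geq0\}$ to the segment $[x_{j-1},x_j]$ and to the point $x_j$ defines maps
$$\sigma_j\colon\cR^0\to\cR^{n-1}\,,\qquad\delta_j\colon\cR^0\to\cR^n\,.$$
Extend them by zero to $\cR$. We have $d\sigma_j=\delta_{j-1}+\delta_j$ and $\sigma_jd=0$, and all products of two of these maps vanish. Put
$$\gamma_j=v_0+\dots+v_{j-1}\,,\qquad\Theta=1+\sum_{j=1}^3\sigma_j\otimes\gamma_j\,.$$
Then $\Theta$ is a degree $0$ involution of $\cR\otimes\hat C$, equal to the identity outside a compact set. By \eqref{eq_sum} we have $\gamma_3=v_3$, and so
$$D:=\Theta(d+\partial)\Theta=D_0+D_1\,,$$
where
$$D_0=d+\sum_{j=0}^3\delta_j\otimes v_j\,,\qquad D_1=\partial+\sum_{j=1}^3\sigma_j\otimes[\partial,\gamma_j]\,.$$

Let $\nu^0=\nu_x^{\rm old}$. By \eqref{eq_small}, $u$ and $v$ lower $\nu^0$ by at most $\mu$. Hence $|\nu_q-\nu^0|\leq2\mu$, and $\gamma_j$ lowers $\nu^0$ by at most $3\mu$. Since $\partial$ raises $\nu^0$ by at least $\kappa$, the operator $D_1$ raises every $\nu_q$ by at least $\kappa-7\mu\geq\kappa/2$. The operator $D_0$ does not lower heights on any stalk, because $\delta_j$ vanishes away from $x_j$. So $D$ descends to $\cR\otimes\cV(\nu)$.

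The resulting complex coincides with $\cR\otimes\hat\cF\simeq\hat\cF$ outside a compact subset of $X$. Gluing these complexes to $\hat\cF$, over all the balls $X$, we obtain a sheaf $\cG$ on $N\times\R$.

\medskip\noindent\emph{Step 4: $\cG$ lies over $L$.}
This is clear outside the balls. Fix $q_*\in X$. We will split $\hat C$ into subspaces of dimension one or two, called blocks, with the following properties near $q_*$:
\begin{itemize}
\item $\nu_{q_*}$ is constant on the nonzero vectors of each block;
\item $(\cR\otimes\cV(\nu),D_0)$ is the direct sum of the contributions of the blocks;
\item each contribution lies over $L$.
\end{itemize}
This suffices. Indeed, filter $\cG$ near $q_*$ by the images of $\cR\otimes\{\nu_{q_*}>r\kappa/2\}$, $r\in\Z$. On a bounded range of $t$ these subcomplexes vanish for $r\gg0$, and they exhaust $\cG$ as $r\to-\infty$. The operator $D_1$ vanishes on the successive quotients, so these are direct sums of contributions of blocks. Now (S1) applies.

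In what follows, bases are homogeneous. Sheets other than $a$ and $b$ always give one-dimensional blocks, contributing shifts of $E_{f_l+c}$.

\smallskip\emph{Case 1: $q_*$ is not a point $x_j$ and is not on a slit.} Near $q_*$ we have $D_0=d$, and $\nu=\nu^{\rm new}\circ\theta_j$ for a single $j$. (If $q_*$ is on a hyperplane, then $f<\ell'$ nearby and any $j$ will do.) Applying $\theta_j$ to bases of the spaces $C_{l,c}$ gives one-dimensional blocks. They contribute shifts of $E_{\tilde f_l+c}$, with $\tilde f_l$ smooth near $q_*$.

\smallskip\emph{Case 2: $q_*\in Z_j$.} Take the blocks $\langle e,ue\rangle$, with $e$ in a basis of $C_{b,c}$. The two heights involved are $\tilde f_b+c$ and $\tilde f_a+c+\ell'$, and they differ by $f-\ell'$. Off the slit we argue as in case 1.

Near an interior point of the slit the first height is the larger one. It is attained by $\theta_je$ on the side of $x_j$, and by $\theta_{j-1}e$ on the side of $x_{j-1}$. These two vectors form a basis of the block, because $\lambda_j\neq\lambda_{j-1}$. Each has the smaller height on the opposite side. Their heights are therefore the smooth functions
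$$m+\text{const}\pm\tfrac12\sgn(y)(f-\ell')\,.$$
So the contribution is a direct sum of two sheaves, each of which lies over $L$.

It remains to consider boundary points of the slit. All the $\theta_j$ fix $ue$, so the contribution is an extension of $E_{\tilde f_b+c}$ by $E_{\tilde f_a+c+\ell'}$. At a boundary point, $df$ tends to $0$. So the Clarke differentials of both functions reduce to the single covector $dm$, which belongs to $L$. We conclude by (S1).

\smallskip\emph{Case 3: $q_*=x_j$.} Take the blocks $\theta_j\langle e,ve\rangle$, with $e$ in a basis of $C_{a,c}$. Center the coordinates at $x_j$, and subtract $m$ and a constant from $t$. Up to a shift in degree, the contribution of a block is then the cone of
$$E_{\beta|q|}\longrightarrow k_{\{0\}\times[0,\infty)}\longrightarrow E_{-\beta|q|}[n]\,,$$
a restriction map followed by the Gysin map. By (S1) it lies over $L$, except possibly for the covectors $(-p,1)$ at the origin with $|p|<\beta$ and their positive multiples.

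The sheaf is conic. By the Fourier--Sato description of the microsupport \cite[theorem 5.5.5]{KS}, these covectors are excluded if its compactly supported cohomology on the half-space $\{t\leq\langle p,q\rangle\}$ vanishes for all $|p|<\beta$. This half-space meets the supports of the first two sheaves only at the origin. It meets the support of the third in a set that fibers over $\R^n$ with compact intervals as fibers. So on cohomology the two maps become
$$k\longrightarrow k\longrightarrow H^*_c(\R^n;k)[n]\,,$$
the identity followed by the Gysin isomorphism. The cone is acyclic, as required.

\medskip\noindent\emph{Step 5: the morphisms.}
Over the contractible set $X$, the morphisms $E_{-c_0}\to\cF\to E_{c_0}$ are represented by a cocycle $e\in\bigoplus C_l$ and a chain map $\varphi\colon\bigoplus C_l\to k$. Regard them as a vector in $\hat C$ and a functional on $\hat C$, using the summand $\cF\subset\hat\cF$. Then $\Theta(1\otimes e)$ is a $D$-cocycle, and $(1\otimes\varphi)\Theta$ is a chain map from $(\cR\otimes\hat C,D)$ to $\cR$.

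Recall that $|f_l|\leq c_0$ and $5\mu<1$. By the estimates of step 3, the cocycle has height greater than $-c_0-1$, and the chain map kills everything of height greater than $c_0+1$. So they define morphisms
$$E_{-c_0-1}\to\cG\to\cR\otimes E_{c_0+1}\simeq E_{c_0+1}$$
over $X$. Outside a compact subset of $X$ these are the original morphisms composed with restriction maps. By the Mayer--Vietoris sequence they extend to $N\times\R$. Their composition is nonzero, since it is nonzero outside the balls.
\end{proof}

\subsection{Summary}

\begin{proof}[Proof of theorem \ref{thm_constr}]
The Lagrangian $L$ is closed, connected and embedded, it has rational periods, and its diffeomorphism type is as in (iii). If $i\notin I$, it carries the zero section with error $c_0+1$, by proposition \ref{prop_sheaf}.

Let $i\in I$. Over $O$ the Lagrangian $L$ is still given by \eqref{eq_graph}. Take $h'$ from lemma \ref{lemma_hprime}. Consider the Hamiltonian $(h'-h)(p)$, multiplied by a cutoff function of $q$ that is supported in $O$ and equal to $1$ near $q_0$. Suppose that $h'-h$ is sufficiently $C^1$-small and supported sufficiently close to $R$. Then the points of $L$ moved by this Hamiltonian remain in the region where the cutoff is $1$. With the appropriate sign, its flow therefore replaces the equation $q=-\nabla h(p)$ by $q=-\nabla h'(p)$. Since $h'$ has no critical points, the resulting Lagrangian misses $T^*_{q_0}N$. The isotopy is supported in $\{q\in O,\ p\in F\}$.

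Now apply the scaling $(q,p,t)\mapsto(q,\lambda p,\lambda t)$. Take $\lambda>0$ rational and so small that $\lambda(c_0+1)\leq\eps$, and that both $L$ and $\{q\in O,\ p\in F\}$ are mapped into $D_\eps$. The image of $L$ is $L_{i,\eps}$, and it satisfies (i)--(iii).

It remains to see that $L_{i,\eps}$ is computable from $i$ and $\eps$. Take $R$ to be bounded by a rational algebraic hypersurface, and $g$ to be a rational polynomial. We used two properties of $g$ besides the regularity of the value $0$. One is that $R_-$ is simple homotopy equivalent to $Q_w$, compatibly up to homotopy with the maps to $R$. The other is that $\pi_1R_+\to\pi_1R$ is an isomorphism. Semialgebraic sets can be triangulated effectively, and both properties have finite combinatorial certificates. So $g$ is found by search.

Every later choice is either explicit or subject to finitely many open conditions on compact sets. This covers $F$, $\iota$, the perturbation of $S$, the isotopy to standard position, the Morse charts, and the functions $f$ satisfying \eqref{eq_small}. The integer $d$ is a common denominator of the numbers $\lambda\ell$ and $\lambda\ell'$. The function $h'$ and the sheaves are used only in the proof, and the algorithm never needs to know whether $w_i=1$.
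\end{proof}

\end{document}
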